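\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\title[Seshadri constants and rational curves of small degree]{On Seshadri constants of klt pairs and rational curves of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ru}[1]{\lceil{#1}\rceil}
\newcommand{\rd}[1]{\lfloor{#1}\rfloor}
\newcommand{\simQ}{\sim_{\mathbb Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
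\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $L$ be an ample Weil divisor on a projective klt $n$-fold $X$ with $L-K_X$ nef, and let $x$ be any point at which $L$ is Cartier. We prove that, up to a factor depending only on $n$, the Seshadri constant of $L$ at $x$ is either at least $1$ or equal to the least degree of a rational curve through $x$. No bound on the global Cartier index or on the discrepancies is assumed. The theorem holds for orbifold divisors on klt pairs, and at non-Cartier points with optimal dependence on the local index. As a consequence, Khinchin's flatness theorem extends from toric varieties to log Calabi--Yau varieties polarized by a boundary divisor.
\end{abstract}
\maketitle

\section{\bf Introduction}

Effective results on linear systems rest on lower bounds for local positivity. For an ample Cartier divisor, such bounds ultimately come from the fact that intersection numbers are positive integers. The polarizations produced by the minimal model program, however, are only $\bQ$-Cartier. Their indices are unbounded in a fixed dimension, and their degrees on curves can be arbitrarily small.

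Our purpose is to determine how small the local positivity of such a divisor can be at a prescribed point. We work over $\bC$, in the following setting.

\begin{defn}\label{def}
Let $B\geq 0$ be a $\bQ$-divisor on a normal variety $X$. A $\bQ$-divisor $M$ is {\it $B$-integral} if, for every prime divisor $P$,
$$\mult_PB\geq 1-\frac1q,\quad\text{where $q$ is the denominator of $\mult_PM$}.$$
An {\it adjoint triple} $(X,B,L)$ consists of a projective klt pair $(X,B)$ and an ample $B$-integral $\bQ$-divisor $L$ such that $L-(K_X+B)$ is nef.
\end{defn}

A Weil divisor is $B$-integral for every $B$. The divisors $\pm(K_X+B)$ are $B$-integral when the coefficients of $B$ have the form $1-\frac1m$. Thus klt canonical models, klt Fano varieties, polarized klt Calabi--Yau varieties and their orbifold versions all give adjoint triples.

To an ample $\bQ$-divisor $L$ and a point $x\in X$ we attach three numbers:
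\begin{align*}
\eps(L,x)&=\inf\Big\{\frac{(L\cdot \Gamma)}{\mult_x\Gamma}\ \Big|\ \Gamma\text{ is a curve through }x\Big\},\\
\delta(L,x)&=\inf\{(L\cdot \Gamma)\mid \Gamma\text{ is a rational curve through }x\},\\
r(L,x)&=\min\{r\in\bZ_{>0}\mid rL\text{ is Cartier at }x\}.
\end{align*}
The first is the Seshadri constant. We set $\delta(L,x)=\infty$ if no rational curve passes through $x$. Clearly $\eps(L,x)\leq\delta(L,x)$.

The earlier results closest to ours are the following.
\begin{itemize}
\item[$\diamond$] When $X$ is smooth and $L$ is Cartier, $|K_X+mL|$ is free and separates points for $m$ bounded in terms of $n=\dim X$, by Angehrn--Siu \cite{AS}. The optimal bound for freeness is announced in \cite{OAI}.

\item[$\diamond$] When $(X,B,L)$ is an adjoint triple and $IL$ is Cartier on all of $X$, Koll\'ar's effective base point free theorem \cite{Kol93} gives $\eps(L,x)\geq c(n)/I$ at every point.

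\item[$\diamond$] When the index is not bounded, there are uniform results at {\it general} points. A bounded multiple of $L$ defines a birational map if $L=K_X$, by Hacon--McKernan--Xu \cite{HMX}. By Birkar \cite[Theorems 1.1 and 1.3]{Bir23}, the same holds for a nef and big Weil divisor $L$ with $L-K_X$ pseudo-effective, provided that $X$ is $\epsilon$-lc for a fixed $\epsilon>0$, or that $X$ is klt with $K_X$ pseudo-effective.

\item[$\diamond$] At special points there is no such uniformity. In response to a question of Xu, Liu--Xie \cite{LX} construct klt surfaces with ample $K_X$ for which no bounded multiple $|mK_X|$ is free of fixed components.

\item[$\diamond$] When $X$ is toric and $x$ lies in the torus, $\frac wn\leq\eps(L,x)\leq w$, where $w$ is the lattice width of the polytope of $L$, by Ambro--Ito \cite[Theorem 0.1]{AI}. They deduce Khinchin's flatness theorem: a convex body of large lattice width contains a lattice point.
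\end{itemize}

Two different phenomena can make a Seshadri constant small.

\begin{exmp}\label{ex}
(1) Take $X=\bP(1,1,k)$, $B=0$ and $L=\OO(1)$. Every smooth point $x$ lies on a rational curve of degree $\frac1k$, so that $\eps(L,x)\leq\frac1k$ although $r(L,x)=1$.

(2) Take $X=\bP(\OO_E\oplus\OO_E(-p))$ over an elliptic curve $E$, with disjoint sections $\Sigma_0$ and $\Sigma_\infty$ of self-intersection $-1$ and $1$. Set
$$B=\big(1-\tfrac1r\big)\Sigma_0,\qquad L=2\Sigma_\infty-\tfrac1r\Sigma_0.$$
Then $L$ is ample and $L-(K_X+B)\equiv3\Sigma_\infty$ is nef. The only rational curves are the fibers, so $\delta(L,x)=2-\frac1r$. For $x\in\Sigma_0$ one has $r(L,x)=r$ and $\eps(L,x)\leq(L\cdot\Sigma_0)=\frac1r$.
\end{exmp}

\noindent{\bf Question A}.
\begin{itemize}
\item[(i)] For an adjoint triple, are rational curves of small degree and a large local index the only obstructions to local positivity at a given point?
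\item[(ii)] Is there a flatness theorem for log Calabi--Yau varieties that are not toric?
\end{itemize}

We answer both parts affirmatively. The first main result is:

\begin{thm}\label{main1}
For every $n$ there is a positive integer $C_n$ such that, for any adjoint triple $(X,B,L)$ of dimension $n$ and any point $x\in X$,
$$\frac1{C_n}\min\Big\{\delta(L,x),\ \frac1{r(L,x)}\Big\}\ \leq\ \eps(L,x)\ \leq\ \delta(L,x).$$
\end{thm}

The same constant $C_n$ serves in all statements below. The denominators of $L$ along $B$ are unrestricted, so Theorem \ref{main1} applies to arbitrarily small multiples of a divisor supported on a reduced anticanonical boundary. This removes the minimum and gives the second main result:

\begin{thm}\label{main2}
Let $X$ be a projective klt $n$-fold and $D$ a reduced divisor such that $(X,D)$ is log canonical and $-(K_X+D)$ is nef. Let $L$ be any ample $\bQ$-divisor supported on $D$.
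\begin{itemize}
\item[(i)] For every $x\in X\setminus D$,
$$\frac1{C_n}\delta(L,x)\leq\eps(L,x)\leq\delta(L,x).$$
\item[(ii)] Let $M\equiv L$ be a $\bQ$-Cartier $\bQ$-divisor whose fractional part is supported on $D$. Then $|\rd M|$ separates any two points of $X\setminus D$ at which $M$ is Cartier and $\delta(L,\cdot)>C_n+1$.
\end{itemize}
\end{thm}

In the toric case $\delta(L,x)$ is the lattice width (see Remark \ref{toric}). There (i) is the theorem of Ambro--Ito up to the value of the constant, and (ii) contains Khinchin's theorem.

Both theorems follow from a Fujita type statement that does not involve the global index.

\begin{thm}\label{main3}
Let $(X,B,L)$ be an adjoint triple of dimension $n$ and $M$ a $\bQ$-Cartier $B$-integral divisor. Let $r\geq1$ and $k\geq0$ be integers and $0<\delta\leq\frac1r$. Assume that
$$M-(K_X+B)-\frac{(k+1)C_n}{\delta}L$$
is nef. Let $U$ be the set of points $x$ at which $rL$ and $M$ are Cartier and $\delta(L,x)>\delta$. Then $U$ is open, $|\rd M|$ separates any two points of $U$, and $|\rd M|$ generates $k$-jets at every smooth point of $U$.
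\end{thm}

\begin{cor}\label{cor}
Let $X$ be a projective klt $n$-fold.
\begin{itemize}
\item[(i)] If $-K_X$ is ample and $K_X$ is Cartier at $x$, then
$$\frac1{2nC_n}\delta(-K_X,x)\leq\eps(-K_X,x)\leq\delta(-K_X,x).$$
\item[(ii)] Let $L$ be an ample Weil divisor with $L-K_X$ nef, and let $U$ be a non-empty open subset of the smooth locus. Set $\tau=\max\{1,\sup_{x\in U}\delta(L,x)^{-1}\}$. Then the least $m$ for which $|mL|$ defines an injective immersion on $U$ satisfies
$$\tau\leq m\leq(4C_n+2)\tau.$$
\end{itemize}
\end{cor}

\begin{rem}
By Example \ref{ex}, both terms of the minimum in Theorem \ref{main1} have the optimal order. The hypotheses are also needed. Small multiples of an ample divisor on an abelian variety show this for $B$-integrality, and Miranda's surfaces \cite[Example 5.2.1]{Laz} show it for the nefness of $L-(K_X+B)$.

Our constant $C_n$ depends on the constants in \cite[Theorem 1.1]{Bir23} and is not explicit. As for Xu's question, when $K_X$ is ample Theorem \ref{main3} shows that a fixed component of $|mK_X|$, $m>C_n$, is covered by rational curves of degree at most $C_n/(m-1)$. We do not address whether such components occur for arbitrarily large $m$ among terminal varieties.
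\end{rem}

Section 2 collects the known theorems that we use and some standard lemmas. Section 3 bounds from below the degrees of non-klt centers. Theorems \ref{main3} and \ref{main1} are proved in Section 4, and Theorem \ref{main2} and Corollary \ref{cor} in Section 5.

We cut down non-klt centers by the method of Angehrn--Siu. A center through a special point need not move in a covering family, and there is no a priori bound on its degree. The main point is that $B$-integrality survives adjunction to such a center. If the center is not covered by rational curves of small degree, one can then round up a multiple of $L$ on a resolution of the center at a controlled cost. The resulting integral adjoint divisor has a $\frac12$-lc minimal model, to which Birkar's theorem applies.

\section{\bf Preliminaries}

\subsection{Convention}
Points are closed unless stated otherwise. Ample and nef $\bQ$-divisors are $\bQ$-Cartier, and so is any divisor appearing in a numerical equivalence. A $\bQ$-divisor is {\it Cartier at $x$} if it is the divisor of a rational function near $x$. If $M$ is Cartier at two distinct points, then $|\rd M|$ {\it separates} them if $H^0(X,\rd M)$ surjects onto the sum of the two fibers. We follow \cite{KM} for singularities of pairs and write $\Nklt$ for the non-klt locus.

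\subsection{Set up}\label{setup}
If $M$ is $B$-integral, then so is $jM$ for every $j\in\bZ$. Comparing coefficients gives
\begin{equation}\label{round}
\ru{jM-B}\leq\rd{jM},\qquad \ru{jM}\leq jM+B.
\end{equation}

For an ample $\bQ$-divisor $L$ on a projective variety $X$ and $\delta>0$, let $R_\delta(L)$ be the union of the rational curves $\Gamma$ with $(L\cdot\Gamma)\leq\delta$. Degrees of curves form a discrete set, so $x\notin R_\delta(L)$ if and only if $\delta(L,x)>\delta$. The set $R_\delta(L)$ is closed. Indeed, $1$-cycles of degree at most $\delta$ form a proper family, and all components of a limit of rational curves are rational (see \cite[II.2]{Kol96}).

\subsection{Known theorems}

\begin{thm}[{\cite[Theorem 1.1]{Bir23}}]\label{birkar}
For every $d$ there is a positive integer $m_d$ with the following property. If $Z$ is a projective $\frac12$-lc variety of dimension $d$ and $D$ is a nef and big Weil divisor with $D-K_Z$ pseudo-effective, then $|m_dD|$ defines a birational map. In particular, $D^d\geq m_d^{-d}$.
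\end{thm}

\begin{thm}[{\cite[Theorem 2]{Kaw}, \cite[Theorem 0.2]{Amb}}]\label{cbf}
Let $h\colon W\to Z$ be a morphism from a smooth projective variety to a normal projective variety with $h_*\OO_W=\OO_Z$. Let $T$ be a $\bQ$-divisor on $W$ with simple normal crossing support, whose horizontal components have coefficients $<1$. Assume that $h_*\OO_W(\ru{-T})$ has rank one and that $K_W+T\simQ h^*G$ for a $\bQ$-Cartier $\bQ$-divisor $G$.

For a prime divisor $P\subset Z$, let $t_P$ be the largest real number $t$ such that $(W,T+th^*P)$ is sub-lc over the generic point of $P$. Set $\Theta=\sum_P(1-t_P)P$. Then
$$G\simQ K_Z+\Theta+J,$$
where $J$ is the push-forward of a nef $\bQ$-divisor on a higher birational model of $Z$.
\end{thm}

The next statement is Koll\'ar's form of the two steps of Angehrn--Siu.

\begin{thm}[{\cite[6.7 and 6.8]{Kol97}}]\label{cut}
Let $(X,B)$ be a projective klt pair of dimension $n$, $x\in X$ a point and $H$ an ample $\bQ$-divisor.
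\begin{itemize}
\item[(1)] If $H^n>n^n$, there is an effective $\bQ$-divisor $G\equiv H$ with $x\in\Nklt(X,B+G)$.
\item[(2)] Let $\Delta\geq0$ be $\bQ$-Cartier. Assume that, near $x$, the pair $(X,B+\Delta)$ is lc and its non-klt locus is an irreducible subvariety $V\ni x$ of dimension $d\geq1$. If $(H^d\cdot V)>d^d$, there are an effective $\bQ$-divisor $G\equiv H$ and rational numbers $0<\eta,u<1$ such that $\Nklt(X,B+(1-\eta)\Delta+uG)$ contains $x$ and has dimension $<d$ at $x$.
\end{itemize}
\end{thm}

\begin{thm}[{\cite{MM}, \cite[Theorem II.5.8]{Kol96}}]\label{bb}
Let $Z$ be a projective variety of dimension $d$ which is smooth along a curve $\Gamma$ with $(K_Z\cdot\Gamma)<0$, and let $N$ be nef. Then through every point of $\Gamma$ there is a rational curve $R$ with
$$(N\cdot R)\leq2d\,\frac{(N\cdot\Gamma)}{-(K_Z\cdot\Gamma)}.$$
\end{thm}

\subsection{Three standard lemmas}

\begin{lem}\label{psef}
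Let $N$ be an ample $\bQ$-divisor on a normal projective variety $Z$ of dimension $d\geq1$, and let $\rho\colon Z'\to Z$ be a resolution. If $R_\delta(N)\neq Z$, then $K_{Z'}+\frac{2d}\delta\rho^*N$ is pseudo-effective.
\end{lem}

\begin{proof}
Otherwise, by \cite{BDPP}, $Z'$ has a covering family of curves $\Gamma$ with $-(K_{Z'}\cdot\Gamma)>\frac{2d}\delta(\rho^*N\cdot\Gamma)\geq0$. By Theorem \ref{bb}, a general point of $Z'$ lies on a rational curve of $\rho^*N$-degree at most $\delta$. Such a curve is not contracted by $\rho$. Hence the closed set $R_\delta(N)$ is dense, a contradiction.
\end{proof}

\begin{lem}\label{tie}
Let $(X,B)$ be a projective klt pair, $L$ an ample $\bQ$-divisor and $\Delta\equiv\lambda L$ an effective $\bQ$-divisor. Let $\xi\in\Nklt(X,B+\Delta)$ be a point, not necessarily closed. Then there is an effective $\bQ$-divisor $\Delta'\equiv\lambda'L$, with $\lambda'\leq\lambda+1$, such that $(X,B+\Delta')$ is lc near $\xi$ and has exactly one lc place whose center contains $\xi$. That center lies in $\Nklt(X,B+\Delta)$.
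\end{lem}

\begin{proof}
After multiplying $\Delta$ by its lc threshold at $\xi$, we may assume that $(X,B+\Delta)$ is lc, but not klt, at $\xi$. Take a log resolution $\mu\colon Y\to X$ which carries an effective exceptional divisor whose negative is $\mu$-ample. Let the $E_i$ be the exceptional divisors together with the strict transforms of the components of $B+\Delta$. Write
$$K_Y+\sum b_iE_i=\mu^*(K_X+B+\Delta),\qquad\mu^*\Delta=\sum d_iE_i.$$
The set $I=\{i\mid\xi\in\mu(E_i),\ b_i=1\}$ is non-empty, and $d_i>0$ for $i\in I$ because $(X,B)$ is klt.

The divisor $\mu^*L-\sum f_iE_i$ is ample for a non-empty open set of positive vectors $(f_i)$. Choose a rational one for which the ratios $d_i/f_i$, $i\in I$, are distinct, and let $u$ be the smallest ratio. Take a general effective $A\simQ\mu^*L-\sum f_iE_i$ and put $G=\mu_*(A+\sum f_iE_i)$. Then $G\simQ L$ and $\mu^*G=A+\sum f_iE_i$.

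Set $\Delta'=(1-\eta)\Delta+\eta uG$ with $\eta>0$ small and rational. The coefficient of $E_i$ becomes $b_i-\eta(d_i-uf_i)$. Among the divisors on $Y$ whose image contains $\xi$, exactly one now has coefficient $1$, its index lies in $I$, and all others have coefficient $<1$.
\end{proof}

\begin{lem}\label{nadel}
Let $(X,B)$ be a projective klt pair, $\Delta\geq0$ a $\bQ$-Cartier $\bQ$-divisor and $\mathcal J$ the multiplier ideal of $(X,B+\Delta)$. Let $M$ be $B$-integral with $M-(K_X+B+\Delta)$ ample. Let $\Sigma$ be a finite set of isolated points of $\Nklt(X,B+\Delta)$ at which $M$ is Cartier. Then the map
$$H^0(X,\rd M)\longrightarrow\bigoplus_{z\in\Sigma}\OO_X(M)_z\otimes\OO_{X,z}/\mathcal J_z$$
is surjective.
\end{lem}

\begin{proof}
Take a log resolution $\mu\colon Y\to X$ of $B$, $\Delta$ and $M$, and write $K_Y+T=\mu^*(K_X+B+\Delta)$. Set $\mathcal F=\mu_*\OO_Y(\ru{\mu^*M-T})$. The Kawamata--Viehweg vanishing theorem gives $H^1(X,\mathcal F)=0$. By \eqref{round} we have $\mathcal F\subset\OO_X(\rd M)$, and $\mathcal F=\mathcal J\otimes\OO_X(M)$ near $\Sigma$. Let $\mathcal F'\subset\OO_X(\rd M)$ be the sheaf which equals $\mathcal F$ away from $\Sigma$ and $\OO_X(M)$ near $\Sigma$. Then $H^0(X,\mathcal F')$ surjects onto $\mathcal F'/\mathcal F$.
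\end{proof}

\section{\bf Some technical theorems}

\subsection{Adjunction for $B$-integral divisors}

The interplay between Weil divisors and the boundary on a non-klt center appears in Birkar's work \cite[Section 3]{Bir19}, which builds on the adjunction of \cite[Section 4]{HMX}. We prove the version that we need by twisting Kawamata's argument \cite{Kaw} for the effectivity of the discriminant with all multiples of $L$.

\begin{prop}\label{adj}
Let $(X,B)$ be a projective klt pair, $L$ an ample $B$-integral divisor and $\Delta\geq0$ a $\bQ$-Cartier $\bQ$-divisor. Let $V\not\subset\Supp L$ be a subvariety of dimension $d\geq1$ with generic point $\xi$. Assume that $(X,B+\Delta)$ is lc near $\xi$, that it has exactly one lc place whose center contains $\xi$, and that this center is $V$.

Let $\nu\colon Z\to V$ be the normalization and $N=\nu^*L$. Then there is a $\bQ$-divisor $\Theta\geq0$ on $Z$ such that $N$ is $\Theta$-integral and
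\begin{equation}\label{adjineq}
\big((K_Z+\Theta)\cdot N^{d-1}\big)\leq\big(\nu^*(K_X+B+\Delta)\cdot N^{d-1}\big).
\end{equation}
\end{prop}

\begin{proof}
Take a log resolution $\mu\colon Y\to X$ of $B$, $\Delta$ and $L$. Write
$$K_Y+W+T=\mu^*(K_X+B+\Delta),$$
where $W$ is the lc place over $V$. Then $W$ is not a component of $T$ or of $\mu^*L$. Let $h\colon W\to Z$ be the induced morphism and set $T_W=T|_W$. The horizontal components of $T_W$ have coefficients $<1$, and
$$K_W+T_W\simQ h^*\nu^*(K_X+B+\Delta).$$
For $j\in\bZ$ put $A_j=\ru{j\mu^*L-T}$. By the normal crossing condition, $A_j|_W=\ru{jh^*N-T_W}$.
\medskip

\noindent{\bf Step 1}. {\it Let $p$ be a scheme point of $V$, and let $f\neq0$ be a rational function on $W$ with $\dv(f)+A_j|_W\geq0$ over a neighborhood of $p$. Then $f\in\bC(Z)$, and $\dv_Z(f)+jN\geq0$ near $\nu^{-1}(p)$.}

We have
$$A_j-W=K_Y+\ru{\mu^*(jL-K_X-B-\Delta)}.$$
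As $\mu$ is birational, the relative Kawamata--Viehweg vanishing theorem gives $R^1\mu_*\OO_Y(A_j-W)=0$. Thus $f$ is the restriction to $W$ of a rational function $g$ with $\dv_Y(g)+A_j\geq0$ over a neighborhood of $p$ in $X$.

By \eqref{round}, $\mu_*A_j\leq\rd{jL}$; if $V$ is a divisor, both sides have coefficient $0$ along it. So $\dv_X(g)+jL$ is an effective $\bQ$-Cartier divisor near $p$. In particular $g$ is regular at $\xi$, and $f=g|_V\in\bC(Z)$. Since $f\neq0$, the divisor $\dv_X(g)+jL$ does not contain $V$. Its pull-back $\dv_Z(f)+jN$ is therefore effective near $\nu^{-1}(p)$.
\medskip

\noindent{\bf Step 2}. {\it Construction of $\Theta$.}

The divisor $\ru{-T_W}$ is effective over $\xi$. Step 1 with $j=0$ and $p=\xi$ then shows that both $h_*\OO_W$ and $h_*\OO_W(\ru{-T_W})$ have rank one. As $Z$ is normal, $h_*\OO_W=\OO_Z$. Theorem \ref{cbf} gives
$$\nu^*(K_X+B+\Delta)\simQ K_Z+\Theta+J,\qquad\Theta=\sum_P(1-t_P)P,$$
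with $(J\cdot N^{d-1})\geq0$. This proves \eqref{adjineq}.
\medskip

\noindent{\bf Step 3}. {\it If $\mult_PN$ has denominator $q\geq1$, then $t_P\leq\frac1q$.}

Suppose that $t_P>\frac1q$. Choose integers $e$ and $j$ with
$$e+j\mult_PN=-\frac1q.$$
Let $p$ be the generic point of $\nu(P)$. By weak approximation, there is $f\in\bC(Z)$ of order $e$ along $P$ and of arbitrarily large order along the other prime divisors of $Z$ over $p$.

Consider a prime divisor $Q\subset W$ whose image in $V$ contains $p$. We claim that
\begin{equation}\label{coef}
\mult_Q\big(\dv_W(f)+jh^*N-T_W\big)>-1.
\end{equation}
If $Q$ is horizontal, this holds because $\mult_QT_W<1$. If $h(Q)$ is a prime divisor other than $P$, it holds by the choice of $f$. If $h(Q)=P$, put $w=\mult_Qh^*P$. Then $\mult_QT_W+t_Pw\leq1$, and the left side of \eqref{coef} equals
$$-\frac wq-\mult_QT_W>-t_Pw-\mult_QT_W\geq-1.$$

By \eqref{coef}, $\dv_W(f)+A_j|_W\geq0$ over a neighborhood of $p$. Step 1 gives $e+j\mult_PN\geq0$, a contradiction. Thus $\mult_P\Theta\geq1-\frac1q$ for all $P$, which says that $\Theta\geq0$ and that $N$ is $\Theta$-integral.
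\end{proof}

\subsection{A lower bound for the degree}

In the next proposition nothing is assumed about the singularities of $(Z,\Theta)$, and $K_Z+\Theta$ need not be $\bQ$-Cartier.

\begin{prop}\label{vol}
Let $Z$ be a normal projective variety of dimension $d\geq1$, $\Theta\geq0$ a $\bQ$-divisor and $N$ an ample $\Theta$-integral divisor. Assume that $R_\delta(N)\neq Z$ and that $((K_Z+\Theta)\cdot N^{d-1})\leq aN^d$ for some $a>0$. Then
$$(N^d)^{1/d}\geq\frac1{m_d\big(2a+1+\frac{4d}\delta\big)}.$$
\end{prop}

\begin{proof}
Take a resolution $\rho\colon Z'\to Z$ such that $N'=\rho^*N$ has simple normal crossing support. Set
$$s=\Big\lfloor\frac{4d}\delta\Big\rfloor+1,\qquad D=2K_{Z'}+\ru{sN'}.$$
Since $\frac s2>\frac{2d}\delta$, Lemma \ref{psef} shows that $D$ and $D-K_{Z'}$ are big.

As $N'$ is semi-ample, we may choose a general effective $G\simQ\frac s2N'$ with small coefficients such that
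$$\Lambda=\tfrac12\big(\ru{sN'}-sN'\big)+G$$
has simple normal crossing support and coefficients at most $\frac12$. Then $(Z',\Lambda)$ is $\frac12$-lc and $D\simQ2(K_{Z'}+\Lambda)$.

By \cite[Theorem 1.2]{BCHM}, the pair $(Z',\Lambda)$ has a $\bQ$-factorial minimal model $\phi\colon Z'\dashrightarrow Z''$. Log discrepancies do not decrease under $\phi$, so $Z''$ is $\frac12$-lc. The Weil divisor $D''=\phi_*D$ is nef and big, and $D''-K_{Z''}=\phi_*(D-K_{Z'})$ is big. Theorem \ref{birkar} gives $(D'')^d\geq m_d^{-d}$.

On a common resolution of $Z'$ and $Z''$, the pull-back of $D$ is the sum of the pull-back of $D''$ and an effective divisor. The Khovanskii--Teissier inequality for the nef divisors $D''$ and $N'$ (see \cite[Theorem 1.6.1]{Laz}) then yields
\begin{equation}\label{low}
(D\cdot N'^{\,d-1})\geq\frac1{m_d}(N^d)^{(d-1)/d}.
\end{equation}
On the other hand, \eqref{round} and $\Theta\geq0$ give
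$$\rho_*D=2K_Z+\ru{sN}\leq2(K_Z+\Theta)+sN.$$
By the projection formula,
\begin{equation}\label{up}
(D\cdot N'^{\,d-1})\leq(2a+s)N^d.
\end{equation}
The proposition follows from \eqref{low} and \eqref{up}.
\end{proof}

\subsection{Isolated non-klt points}

Let $(X,B)$ be a projective klt pair, $L$ an ample $\bQ$-divisor and $x\in X$. For positive integers $\kappa$ and $\tau$ we consider the following condition.
\medskip

\noindent{\bf ($\mathcal C_{\kappa,\tau}$)} {\it The inequality
$$(L^d\cdot V)^{1/d}\geq\frac1{\kappa(\lambda+\tau)},\qquad d=\dim V,$$
holds for $V=X$ and $\lambda=0$. It also holds whenever $\Delta\equiv\lambda L$ is an effective $\bQ$-divisor and $V\ni x$ is a positive-dimensional irreducible component of $\Nklt(X,B+\Delta)$.}
\medskip

Set $\kappa_n=(4n+5)\max\{m_1,\dots,m_n\}$.

\begin{prop}\label{centers}
Let $(X,B,L)$ be an adjoint triple of dimension $n$ and $0<\delta\leq1$. If $L$ is Cartier at $x$ and $x\notin R_\delta(L)$, then $(\mathcal C_{\kappa_n,\tau})$ holds at $x$ with $\tau=\ru{1/\delta}$.
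\end{prop}

\begin{proof}
For $V=X$, apply Proposition \ref{vol} with $\Theta=B$ and $a=1$.

Now let $V\ni x$ be a component of $\Nklt(X,B+\Delta)$ of dimension $d\geq1$, where $\Delta\equiv\lambda L$. Apply Lemma \ref{tie} at the generic point of $V$ to get $\Delta'\equiv\lambda'L$ with $\lambda'\leq\lambda+1$. The resulting center contains $V$ and lies in $\Nklt(X,B+\Delta)$, so it equals $V$. Since $L$ is Cartier at $x$, we may add a principal divisor to $L$ and assume $x\notin\Supp L$. This preserves $B$-integrality.

Proposition \ref{adj}, applied to $\Delta'$, gives $Z$, $N$ and $\Theta$. As $L-(K_X+B)$ is nef,
$$\big((K_Z+\Theta)\cdot N^{d-1}\big)\leq(\lambda+2)N^d.$$
The finite map $\nu$ sends $R_\delta(N)$ into $R_\delta(L)$, which misses $x$. Hence $R_\delta(N)\neq Z$, and Proposition \ref{vol} applies with $a=\lambda+2$. It remains to note that $2\lambda+5+\frac{4d}\delta\leq(4n+5)(\lambda+\tau)$.
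\end{proof}

\begin{prop}\label{isolate}
Let $(X,B)$ be a projective klt pair of dimension $n$ and $L$ an ample $\bQ$-divisor. Assume $(\mathcal C_{\kappa,\tau})$ at $x$. Then there is an effective $\bQ$-divisor $\Delta\equiv\lambda L$, with $\lambda<(6n\kappa)^n\tau$, such that $x$ is an isolated point of $\Nklt(X,B+\Delta)$.
\end{prop}

\begin{proof}
Theorem \ref{cut}(1) with $H=2n\kappa\tau L$ gives $\Delta\equiv\lambda L$ such that $x\in\Nklt(X,B+\Delta)$ and $\lambda+\tau\leq6n\kappa\tau$.

Suppose that we have an effective $\Delta\equiv\lambda L$ whose non-klt locus has positive dimension at $x$. Apply Lemma \ref{tie} at $x$ to get $\Delta'\equiv\lambda'L$. Near $x$, the pair $(X,B+\Delta')$ is lc, and its non-klt locus is an irreducible $V\subset\Nklt(X,B+\Delta)$. If $V=\{x\}$, put $\Delta''=\Delta'$. Otherwise $(\mathcal C_{\kappa,\tau})$ allows us to apply Theorem \ref{cut}(2) to $\Delta'$ with
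$$H=2n\kappa(\lambda+1+\tau)L,$$
and we let $\Delta''$ be the resulting divisor. In both cases the non-klt locus still contains $x$, its dimension at $x$ has dropped, and $\Delta''\equiv\lambda''L$ with
$$\lambda''+\tau\leq(1+2n\kappa)(\lambda+1+\tau)\leq6n\kappa(\lambda+\tau).$$
After at most $n-1$ such steps, $x$ is isolated.
\end{proof}

\section{\bf Seshadri constants of adjoint triples}

We set
$$A_n=2(24n\kappa_{2n})^{2n},\qquad C_n=(n+1)(A_n+2).$$

\subsection{Separation of two points}

Two points of $X$ will be treated as one point of the symmetric square.

\begin{prop}\label{two}
Let $(X,B,L)$ be an adjoint triple of dimension $n$, $r\geq1$ an integer and $0<\delta\leq\frac1r$. Let $M$ be a $B$-integral divisor such that $M-(K_X+B)-\frac{A_n}\delta L$ is nef. Then $|\rd M|$ separates any two distinct points $x,y\notin R_\delta(L)$ at which $rL$ and $M$ are Cartier.
\end{prop}

\begin{proof}
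Replacing $(L,\delta)$ by $(rL,r\delta)$, we may assume that $r=1$. Put $\tau=\ru{1/\delta}\leq2/\delta$.
\medskip

\noindent{\bf Step 1}. {\it The product.}

Let $X_2=X\times X$. For a divisor $G$ on $X$, write $G_2=p_1^*G+p_2^*G$. Then $(X_2,B_2,L_2)$ is an adjoint triple of dimension $2n$, and $L_2$ is Cartier at $(x,y)$. A rational curve through $(x,y)$ has a non-constant projection, whose image is a rational curve through $x$ or $y$ of no larger degree. So $(x,y)\notin R_\delta(L_2)$. By Proposition \ref{centers}, $(\mathcal C_{\kappa_{2n},\tau})$ holds at $(x,y)$.
\medskip

\noindent{\bf Step 2}. {\it The symmetric square.}

Let $\pi\colon X_2\to S$ be the quotient by the exchange of factors, and put $z=\pi(x,y)$. Since $B_2$ and $L_2$ are invariant, there are a $\bQ$-divisor $B_S\geq0$ and an ample $\bQ$-divisor $H$ on $S$ with
$$K_{X_2}+B_2=\pi^*(K_S+B_S),\qquad L_2=\pi^*H.$$
The pair $(S,B_S)$ is klt by \cite[Proposition 5.20]{KM}. As $x\neq y$, the map $\pi$ is \'etale over a neighborhood of $z$.

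Let $\Delta\equiv\lambda H$ be effective, and let $V\ni z$ be a component of $\Nklt(S,B_S+\Delta)$ of dimension $d\geq1$. A component $\widetilde V$ of $\pi^{-1}(V)$ through $(x,y)$ is then a $d$-dimensional component of $\Nklt(X_2,B_2+\pi^*\Delta)$, and
$$(L_2^d\cdot\widetilde V)\leq2(H^d\cdot V).$$
Likewise $L_2^{2n}=2H^{2n}$. Thus $(S,B_S)$ and $H$ satisfy $(\mathcal C_{2\kappa_{2n},\tau})$ at $z$.

Proposition \ref{isolate} gives an effective $\Delta\equiv\lambda H$, with $\lambda<A_n/\delta$, such that $z$ is isolated in $\Nklt(S,B_S+\Delta)$. Hence both $(x,y)$ and $(y,x)$ are isolated points of $\Nklt(X_2,B_2+\pi^*\Delta)$.
\medskip

\noindent{\bf Step 3}. {\it Conclusion.}

The divisor $M_2$ is $B_2$-integral, and $M_2-(K_{X_2}+B_2+\pi^*\Delta)$ is ample. By Lemma \ref{nadel}, some section of $\rd{M_2}$ vanishes at $(y,x)$ but not at $(x,y)$. Computing on the smooth loci, we have
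$$H^0(X_2,\rd{M_2})=H^0(X,\rd M)\otimes H^0(X,\rd M).$$
Let $e_x$ and $e_y$ be the evaluation functionals on $H^0(X,\rd M)$ in local trivializations. We have just shown that $e_x\otimes e_y\neq e_y\otimes e_x$. So $e_x$ and $e_y$ are linearly independent.
\end{proof}

\subsection{Seshadri constants and jets}

\begin{prop}\label{sesh}
Let $(X,B,L)$ be an adjoint triple of dimension $n$. If $rL$ is Cartier at $x$, $0<\delta\leq\frac1r$ and $x\notin R_\delta(L)$, then
$$\eps(L,x)\geq\frac\delta{A_n+2}.$$
\end{prop}

\begin{proof}
Let $m$ be the least multiple of $r$ with $m\geq1+A_n/\delta$. Then $m\leq(A_n+2)/\delta$, and Proposition \ref{two} applies to $M=mL$.

Let $\Gamma$ be a curve through $x$. A general point $y\in\Gamma$ lies outside $R_\delta(L)$, and $rL$ is Cartier at $y$. So there is an effective divisor $E=\dv(g)+mL$ which contains $x$ but not $y$. It does not contain $\Gamma$ and it is Cartier at $x$. Therefore
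$$m(L\cdot\Gamma)=(E\cdot\Gamma)\geq\mult_x\Gamma.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The upper bound is immediate from the definitions. For the lower bound, apply Proposition \ref{sesh} with $r=r(L,x)$ and let $\delta$ tend to $\min\{\delta(L,x),\frac1r\}$ from below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The set $U$ is open by Subsection \ref{setup}, and its points are separated by Proposition \ref{two}.

Let $x\in U$ be a smooth point, and let $\sigma$ be the blow-up of $x$ with exceptional divisor $E$. Choose a rational number $\lambda$ with
$$\frac{(n+k)(A_n+2)}\delta<\lambda<\frac{(k+1)C_n}\delta.$$
By Proposition \ref{sesh}, $\lambda\sigma^*L-(n+k)E$ is ample. Take a general effective $\bQ$-divisor $G$ with small coefficients in its $\bQ$-linear system, and set
$$\Delta=\sigma_*\big(G+(n+k)E\big)\simQ\lambda L.$$
Then $(X,B+\Delta)$ is klt away from $x$, and $\mult_x\Delta\geq n+k$. Its multiplier ideal is therefore contained in $\mathfrak m_x^{k+1}$ (see \cite[Proposition 9.3.2]{Laz}). Since $M-(K_X+B+\Delta)$ is ample, Lemma \ref{nadel} shows that $|\rd M|$ generates $k$-jets at $x$.
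\end{proof}

\section{\bf Log Calabi--Yau varieties and Fano varieties}

\subsection{The flatness theorem}

Within this subsection, $X$, $D$ and $L$ are as in Theorem \ref{main2}. Note that $D$ is $\bQ$-Cartier, because $K_X$ and $K_X+D$ are.

\begin{lem}\label{scale}
Let $k$ be a positive integer. For all sufficiently large and divisible $q$, the triple $\big(X,(1-\frac1q)D,\frac1kL\big)$ is an adjoint triple.
\end{lem}

\begin{proof}
Put $B=(1-\frac1q)D$. The pair $(X,B)$ is klt, since $X$ is klt and $(X,D)$ is lc. If $\frac qkL$ has integer coefficients, then $\frac1kL$ is $B$-integral, because it is supported on $D$. Finally,
$$\tfrac1kL-(K_X+B)=\big(\tfrac1kL+\tfrac1qD\big)-(K_X+D)$$
is ample for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(i) The divisor $\frac1kL$ is Cartier on $X\setminus D$ for every $k$. By Lemma \ref{scale} and Theorem \ref{main1},
$$C_n\,\eps(L,x)\geq\min\{\delta(L,x),k\}$$
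for all $x\in X\setminus D$. Now let $k\to\infty$.

(ii) Take $k=C_n+1$ and $L'=\frac1kL$. Choose $q$ in Lemma \ref{scale} so that $qM$ also has integer coefficients. Then $M$ is $B$-integral for $B=(1-\frac1q)D$, and
$$M-(K_X+B)-C_nL'\equiv L'-(K_X+B)$$
is nef. At the two given points, $\delta(L',\cdot)>1$. Apply Theorem \ref{main3} to $(X,B,L')$ with $r=\delta=1$ and jets of order $0$.
\end{proof}

\begin{rem}\label{toric}
Suppose that $(X,D)$ is toric and that $L$ has polytope $\Box$. For a cocharacter $v$, put $\psi(v)=-\min_{u\in\Box}\langle u,v\rangle$. The lattice width $w$ of $\Box$ is the minimum of $\psi(v)+\psi(-v)$ over $v\neq0$.

A curve $\Gamma$ meeting the torus determines non-zero cocharacters $v_1,\dots,v_l$ at its places at infinity, with $\sum v_i=0$. By subadditivity,
$$(L\cdot\Gamma)=\sum\psi(v_i)\geq\psi(v_1)+\psi(-v_1)\geq w.$$
Equality holds for the translates of a suitable one-parameter subgroup. Thus $\delta(L,x)=w$ on the torus. Since $H^0(X,\rd L)$ has a basis indexed by the lattice points of $\Box$, Theorem \ref{main2}(ii) implies that a rational polytope of lattice width greater than $C_n+1$ contains a lattice point.
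\end{rem}

\subsection{Weil divisors}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) General complete intersection curves lie in the smooth locus of $X$. By Theorem \ref{bb}, the closed set $R_{2n}(-K_X)$ is dense, and so equals $X$. Hence
$$\min\{\delta(-K_X,x),1\}\geq\frac1{2n}\delta(-K_X,x).$$
Now apply Theorem \ref{main1} to $(X,0,-K_X)$.

(ii) If $|mL|$ defines an injective morphism on $U$, then $m(L\cdot\Gamma)\geq1$ for every curve $\Gamma$ meeting $U$, as in the proof of Proposition \ref{sesh}. This gives $m\geq\tau$.

Conversely, $L$ is Cartier on $U$, and $\delta(L,x)>\frac1{2\tau}$ for all $x\in U$. Apply Theorem \ref{main3} with $r=k=1$ and $\delta=\frac1{2\tau}$. It shows that $|mL|$ separates points and tangent vectors on $U$ for every $m\geq1+4C_n\tau$. The least such integer is at most $(4C_n+2)\tau$.
\end{proof}

\end{document}
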